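\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\BHT}{\mathrm{BHT}_{\vec b}}
\newcommand{\T}{\mathcal T}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathsf M}
\newcommand{\ff}{\mathbf f}
\newcommand{\size}{\mathrm{size}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\title[A logarithmic endpoint bound]{A logarithmic endpoint bound for the bilinear Hilbert transform at $L^{1/2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an endpoint estimate for every non-degenerate bilinear Hilbert transform at the corner $L^1\times L^1\to L^{1/2}$ of its range. For sets $F_j$ of finite measure and functions $|f_j|\le\one_{F_j}$, with $f_3$ supported in a suitable major subset of $F_3$,
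\[
|\langle \mathrm{BHT}(f_1,f_2),f_3\rangle|\le C\,|F_1||F_2||F_3|^{-1}\log^M\Big(e+\frac{|F_3|}{\min\{|F_1|,|F_2|\}}\Big),
\]
where $M$ is an absolute constant. Some loss is known to be necessary. The estimates available from the recent proofs of boundedness for $p>1/2$ lose an arbitrarily small power.

We deduce that the operator norm blows up only polynomially as the exponents approach the corner, and that the operator maps $L\log^AL\times L\log^AL$ locally into $L^{1/2}$ for an absolute $A$. The proof splits both input sets, at all scales at once, into pieces that are spread with respect to Bohr sets. Pairs of pieces are then estimated by a Hilbert space valued time-frequency inequality.
\end{abstract}

\maketitle

\section{Introduction and main results}

Three classical facts describe the Hilbert transform near $L^1$: it has weak type $(1,1)$, it maps $L\log L$ locally into $L^1$, and its norm on $L^p$ grows like the dual exponent $p'$. Bilinear Calder\'on-Zygmund operators behave similarly near $L^1\times L^1$, which they map into $L^{1/2,\infty}$ \cite{GT,KS}. We prove counterparts of all three facts, with additional powers, for the bilinear Hilbert transforms
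\[
\BHT(f_1,f_2)(x)=\mathrm{p.v.}\int_\R f_1(x-b_1t)f_2(x-b_2t)\,\frac{dt}{t}.
\]
We always assume that $b_1,b_2,0$ are distinct. Pairing with a third function and changing variables gives the form
\[
\Lambda_{\vec\beta}(f_1,f_2,f_3)=\int_\R\mathrm{p.v.}\int_\R\prod_{j=1}^3f_j(x-\beta_jt)\,\frac{dt}{t}\,dx,
\]
where $\vec\beta$ is a unit vector with distinct entries, orthogonal to $(1,1,1)$.

Lacey and Thiele \cite{LT1,LT2} proved that
\begin{equation}\label{LT}
\|\BHT(f_1,f_2)\|_p\le C\|f_1\|_{p_1}\|f_2\|_{p_2},\qquad \tfrac1p=\tfrac1{p_1}+\tfrac1{p_2},
\end{equation}
for $1<p_1,p_2\le\infty$ and $2/3<p<\infty$. For a long time the endpoint theory was centered on the line $p=2/3$. There Bilyk and Grafakos \cite{BG} obtained restricted estimates with a logarithmic correction. Di Plinio and Thiele \cite{DPT} reduced the correction to a double logarithm on the open segment, and Di Plinio \cite{DP} and Hu \cite{Hu} removed it.

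Below $2/3$ the usual wave packet sums with arbitrary signs are unbounded \cite{Lac}. Nevertheless, \eqref{LT} has now been established for all $p>1/2$ by Alves and Grafakos \cite{AG2}, by Cao, Yang, Yuan and Zhao \cite{CYYZ}, and by Lie \cite{Lie}. See also \cite{U} for the dependence on the slopes. The extreme point of the region of boundedness is therefore $L^1\times L^1\to L^{1/2}$.

At this point even the restricted weak type estimate fails \cite{AG1}. The proofs in \cite{AG2,CYYZ} approach it with the loss of an arbitrarily small power of the ratio of the measures. To our knowledge, a logarithmic loss has been obtained only for the positive bilinear maximal function \cite{AG3}. Our main result gives it for the singular integral. As usual, $F'\subset F$ is called \emph{major} if $|F'|\ge|F|/2$.

\begin{theorem}\label{main}
There is an absolute constant $M$ with the following property. Given sets $F_1,F_2,F_3\subset\R$ of finite positive measure, there is a major subset $F_3'$ of $F_3$ such that
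\[
|\Lambda_{\vec\beta}(f_1,f_2,f_3)|\le C_{\vec\beta}\,\frac{|F_1||F_2|}{\max_j|F_j|}\,\log^M\Big(e\,\frac{\max_j|F_j|}{\min_j|F_j|}\Big)
\]
for all $|f_1|\le\one_{F_1}$, $|f_2|\le\one_{F_2}$, $|f_3|\le\one_{F_3'}$.
\end{theorem}

The main case is the one where $F_3$ is the largest set. In the other cases the factor $|F_3|/\max_j|F_j|$ absorbs part of the logarithm, so the estimate in the abstract holds for all sets. In terms of level sets the result reads as follows.

\begin{corollary}\label{level}
For all $|f_j|\le\one_{F_j}$ and $\lambda>0$,
\[
\big|\{|\BHT(f_1,f_2)|>\lambda\}\big|\le C_{\vec\beta}\,\lambda^{-1/2}\log^{M/2}(e+1/\lambda)\,(|F_1||F_2|)^{1/2}.
\]
\end{corollary}

In \cite[Section 14.4]{AG2}, the best factor in place of the logarithm is placed between $c\sqrt{\log\log(1/\lambda)}$ and $C_\delta\lambda^{-\delta}$ for small $\lambda$, and the question of a quantitative upper bound is raised. Corollary \ref{level} supplies one, for all slopes. We do not determine the best $M$, and the value given by our proof is large. We also do not treat maximal truncations.

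We describe the method. Let $K$ be the ratio of the largest to the smallest measure. If a set of density $\alpha$ in an interval looks random, then its Fourier coefficients have $\ell^4$ norm about $\alpha$. For two such sets, H\"older's inequality with exponents $(4,4,2)$ on the Fourier side gives the desired product of densities at a single scale. A general set can be cut into pieces that look random inside Bohr sets, whose rank is a power of $\log K$. To end with a logarithmic bound, we can afford no factor exponential in the rank, no constant factor at each of the $\log K$ possible densities, and no dependence on the number of scales.

Several ingredients are not ours. The removal of structured subsets along a dyadic tree at increasing thresholds, and a Rademacher-Menshov decomposition, appear in \cite{AG2}. Logarithmically many densities are used in \cite{AG3}. In \cite{CYYZ}, the inputs are localized by a Gaussian window and the third function by its convolution square, and a fourth moment is bounded by Kelley-Meka sifting and Croot-Sisask almost periodicity. Counting trees by an $L^4$ Fourier norm is a theme of \cite{Lie}. The use of wave packets with faster than polynomial decay comes from \cite{DPT}.

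We combine these ingredients differently. First, we keep the position of the window as a Hilbert space variable. The rank then drops out by log-convexity, with no need for a sharp Young inequality. Second, the resulting $\ell^4$ bound holds for every subset of a piece, and its square is linear in the measure of the subset. This lets us sum the Rademacher-Menshov blocks through a Carleson condition, however many scales there are. Third, we decompose both sets, the second relative to the Bohr sets of the first, so that one window serves for both.

\subsection*{Outline of the article}
Sections \ref{secBohr} and \ref{secdec} concern sets only. The first bounds the autocorrelation of a spread set, and the second decomposes an arbitrary set into spread ones. Section \ref{secmodel} introduces the model sums and Section \ref{secsize} contains the time-frequency analysis. The two threads meet in the forest estimate of Section \ref{secforest}. Theorem \ref{main} and Corollary \ref{level} are proved in Section \ref{secproof}. The blow-up rate of \eqref{LT} and the Orlicz bound are stated in Section \ref{seccor} and proved in Section \ref{seccorpf}.

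\subsection*{Notational remarks}
Throughout, $K$ exceeds a large constant depending on $\vec\beta$, and
\[
L=\log K,\qquad H=L^{20}.
\]
The letter $C$ without subscript denotes an absolute constant that may change from line to line. The constants implied by $\lesssim$ may depend on $\vec\beta$, and $A\lessapprox B$ means $A\lesssim L^CB$. We write $e(t)=e^{2\pi it}$, $\|t\|_{\mathbb T}$ for the distance to the integers, and $\M$ for the uncentered Hardy-Littlewood maximal function. All sets are measurable. Hilbert spaces are separable and their norms are written $|\cdot|$. The parent of a dyadic interval $Q$ is $\widehat Q$.

\section{Bohr sets and spread sets}\label{secBohr}

A \emph{Bohr datum} is a pair $B=(\Theta,\rho)$ with $\Theta\subset\R$ finite and $0<\rho\le1$. For $s>0$ put
\[
N_{B,s}(t)=\max\Big\{\frac{|t|}{s},\ \max_{\theta\in\Theta}\frac{\|\theta t\|_{\mathbb T}}{\rho}\Big\},\qquad B(s)=\{N_{B,s}<1\}.
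\]
The function $N_{B,s}$ is even and subadditive. We call $(\Theta',\rho')$ a \emph{$d$-refinement} of $B$ if $\Theta'$ arises by adding at most $d$ elements to $\Theta$ and $e^{-d}\rho\le\rho'\le\rho$. A datum is \emph{admissible} if it is an $\frac12L^9$-refinement of the trivial datum $(\emptyset,1)$. All data that we meet are $L^9$-refinements of the trivial one.

For such data and $N=N_{B,1}$,
\begin{equation}\label{vol}
|\{N<r\}|\le2r\quad(r>0),\qquad |\{N<r\}|\ge(r\rho)^{\#\Theta}r\ge e^{-H}\quad(K^{-10}\le r\le1).
\end{equation}
For the lower bound, find a cube of side $r\rho$ in $\mathbb T^\Theta$ that contains $(\theta t)_\theta$ for a proportion $(r\rho)^{\#\Theta}$ of the $t\in[0,r)$, and take differences. By \eqref{vol} and pigeonholing, for each $1\le i\le9$ there is a \emph{regular radius} $r\in[K^{-i},2K^{-i}]$, meaning that
\begin{equation}\label{reg}
|\{N<r+K^{-i}/(3H)\}|\le2|\{N<r\}|.
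\end{equation}

A set $F$ is \emph{$(\alpha,B,d)$-spread at scale $s$} if
\[
|A|<\alpha\,|A+B'(s)|
\]
for every nonempty $A\subset F$ and every $d$-refinement $B'$ of $B$. Subsets of spread sets are spread.

The proof of the next proposition follows the scheme of Kelley and Meka \cite{KM} in the form of \cite{BS}. Its second and third steps are those of \cite{Ch,CS,Sa,SS}. We give the details because we need a version on $\R$ with no lower bound on $|F|$.

\begin{proposition}\label{inverse}
Let $B$ be admissible, let $\alpha\ge K^{-2}$, and let $F$ be a set of finite measure that is $(\alpha,B,L^5)$-spread at scale $s$. Let $W\ge0$ satisfy $W(t+v)\le2W(t)$ whenever $N_{B,s}(v)\le K^{-1}$. Then
\[
\int_{|t|\le s}|F\cap(F+t)|^2\,W(t)\,dt\lesssim\alpha^2|F|^2\int_{|t|\le2s}W(t)\,dt .
\]
\end{proposition}

\begin{proof}
We may assume $s=1$ and $|F|>0$. Write $N=N_{B,1}$, $B_r=\{N<r\}$ and $g(t)=|F\cap(F+t)|/|F|$. Choose regular radii $r_1\sim K^{-2}$ and $r_2\sim K^{-3}$, and let $\mu_i$ be the uniform probability measure on $B_{r_i}$. For $t_0\in\R$ define $a\ge0$ by
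\[
a^2=\iint g(t_0+y-y')^2\,d\mu_1(y)\,d\mu_2(y').
\]
We show that $a\le25\alpha$. Since $N(y-y')\le K^{-1}$, the proposition then follows upon multiplying $a^2$ by $W(t_0)$ and integrating over $|t_0|\le2$. We may assume $a\ge K^{-2}$.

\emph{Step 1: sifting.} Let $S=\{t:g(t_0+t)\ge a/10\}$. For $x\in\R^2$ put
\[
A_1=B_{r_1}\cap\bigcap_{i=1,2}(F-x_i-t_0),\qquad A_2=B_{r_2}\cap\bigcap_{i=1,2}(F-x_i).
\]
For $y\in B_{r_1}$ and $y'\in B_{r_2}$ we have
\[
\int\one_{A_1}(y)\one_{A_2}(y')\,dx=|F|^2g(t_0+y-y')^2,\qquad\int\mu_i(A_i)\,dx=|F|^2 .
\]
Thus $\int\mu_1(A_1)\mu_2(A_2)\,dx=a^2|F|^2$. The $x$ with $\min_i\mu_i(A_i)<a^2/4$ contribute at most half of this integral, and the pairs with $y-y'\notin S$ contribute at most one hundredth. So we can fix $x$ such that $\mu_i(A_i)\ge K^{-5}$ for $i=1,2$, and $y-y'\in S$ with probability at least $0.98$ for independent uniform $y\in A_1$, $y'\in A_2$.

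\emph{Step 2: almost periods.} Let $q=\lceil10L\rceil$ and $B^+=B_{r_1+K^{-2}/(3H)}$, so that $|B^+|\le2K^5|A_1|$. Let $u(z)$ be the probability that $z-y'\in S$. Call $\vec y\in A_2^k$ \emph{good} if $u_{\vec y}=k^{-1}\sum_i\one_S(\cdot-y_i)$ is within $1/(100q)$ of $u$ in $L^q(B^+)$, with normalized measure. By the Marcinkiewicz-Zygmund inequality there is $k\sim q^3$ for which the good tuples have measure at least $|A_2|^k/2$.

Let $\pi_0$ be the probability measure with density proportional to $e^{-K^5N}$. By \eqref{vol}, $\pi_0(B_{K^{-4}})\ge1/2$. By \eqref{reg}, $|B_{r_2+K^{-4}}|\le2K^5|A_2|$. Fubini's theorem on $(B_{r_2+K^{-4}})^k\times B_{K^{-4}}$ therefore gives a tuple $\vec y$ for which
\[
T=\{t\in B_{K^{-4}}:\vec y+(t,\dots,t)\text{ is good}\}
\]
satisfies $\pi_0(T)\ge\frac14(2K^5)^{-k}\ge e^{-CL^4}$.

For $t\in T$ and $w\in B_{2qK^{-4}}$, H\"older's inequality shows that the mean of $|u(\cdot+w+t)-u_{\vec y}(\cdot+w)|$ over $A_1$ is at most $e/(100q)$. Let $\mu_T$ be $\pi_0$ conditioned on $T$. Let $\nu$ be the law of $y-y'+\sum_{i=1}^q(t_i-t_i')$, where all variables are independent and $t_i,t_i'$ have law $\mu_T$. Adding one difference at a time, we get
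\[
\nu(S)\ge0.98-2e/100\ge0.9 .
\]

\emph{Step 3: the large spectrum.} Let $\Delta=\{\xi:|\widehat{\mu_T}(\xi)|\ge1/2\}$. Given $\pi_n$, look for $\xi_{n+1}\in\Delta$ with $|\widehat{\pi_n}(\xi_{n+1})|\le\|\pi_n\|/10$. If there is one, choose $|\omega|=1$ with $\int\operatorname{Re}\omega e(\xi_{n+1}t)\,d\mu_T\ge1/2$ and put
\[
\pi_{n+1}=\big(1+\tfrac14\operatorname{Re}\omega e(\xi_{n+1}t)\big)\pi_n .
\]
Then $\|\pi_n\|\le e^{n/40}$. Since $\log(1+z)\ge z-z^2$ for $|z|\le1/4$, Jensen's inequality gives
\[
e^{n/16}\le\int\frac{d\pi_n}{d\pi_0}\,d\mu_T\le\frac{\|\pi_n\|}{\pi_0(T)}.
\]
So the process stops at some $n\le CL^4$, and then $|\widehat{\pi_n}|>\|\pi_n\|/10$ on $\Delta$.

Let $\Theta''=\Theta\cup\{\xi_1,\dots,\xi_n\}$ and $N''=N_{(\Theta'',\rho),1}$. Let $P=\{N''<r\}$ with a regular radius $r\sim K^{-9}$. Translation by $v\in P$ changes the density of $\pi_n$ by a factor $1+O(K^{-4})$. Hence $|1-e(\xi v)|\le CK^{-4}$ for all $\xi\in\Delta$ and $v\in P$.

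\emph{Step 4: a dense subset.} We have $|\widehat\nu|\le|A_1|^{-1}|\widehat{\one_{A_1}}|\,|\widehat{\mu_T}|^{2q}$, and the translates of $\nu$ by $v\in P$ are supported in $B^+$. By Cauchy-Schwarz and Plancherel,
\[
\|\nu-\nu(\cdot+v)\|_1\le|B^+|^{1/2}|A_1|^{-1/2}\max\{CK^{-4},2\cdot4^{-q}\}\le0.1,\qquad v\in P.
\]
Averaging over $v$, we find a translate of $P$ on which $g$ has mean at least $0.08a$. Since $g$ is an average of translates of $\one_F$, some set $A=F\cap(y_0+P)$ has $|A|\ge0.08a|P|$.

Now $B'=(\Theta''\cup\{1/2\},\rho K^{-10})$ is an $L^5$-refinement of $B$, and $B'(1)\subset\{N''<2K^{-10}\}$. By \eqref{reg}, $|A+B'(1)|\le2|P|\le25|A|/a$. As $F$ is spread, $a\le25\alpha$.
\end{proof}

The next lemma says that a Bohr set is evenly distributed on each of a few ranges of scales.

\begin{lemma}\label{ranges}
Let $B=(\Theta,\rho)$ be admissible. Any finite set of consecutive dyadic lengths can be split into $O(H)$ ranges $[s_-,s_+]$ with the following property. For every $|u|\le s_+$ there is $|t|\le s_-$ with $\|\theta(u-t)\|_{\mathbb T}\le\rho/K$ for all $\theta\in\Theta$.
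\end{lemma}

\begin{proof}
Let $O(s)$ be the open $\rho/(2K)$-neighborhood of $\{(\theta t)_\theta:|t|\le s\}$ in $\mathbb T^\Theta$, for the sup metric. Its Haar measure $h(s)$ is nondecreasing and lies in $[e^{-H},1]$. Suppose the property fails for $[s_-,s_+]$ at $u$. Then $O(s_-/2)$ and its translate by $(\theta u)_\theta$ are disjoint subsets of $O(2s_+)$, so $h(2s_+)\ge2h(s_-/2)$.

A single length always has the property. Choose maximal ranges greedily, starting from the largest length. Every range but the last has $h(2s_+)\ge2h(s_-/4)$, so $h(2s_+)$ halves at least every three ranges.
\end{proof}

\section{A multi-scale decomposition into spread sets}\label{secdec}

A \emph{tree} is a finite collection $\T$ of dyadic intervals, all contained in one member $I_\T$, which includes every dyadic interval between a member and $I_\T$. We call $I_\T$ the \emph{top}. The \emph{leaves} are the maximal dyadic subintervals of $I_\T$ that are not in $\T$. They partition $I_\T$, and their parents are in $\T$.

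Fix $d\le L^7$ and a number $0<|\gamma|\le1$, which will depend only on $\vec\beta$. A \emph{$(\gamma,d)$-forest} $\F$ is a collection of pairwise disjoint trees $\T$, equipped with pairwise disjoint sets $F_\T\subset I_\T$. It comes with a dyadic interval $I_\F$ containing all the tops, an admissible datum $B_\F$, and numbers $K^{-2}\le\alpha_\F\le1$ and $e^{-CH}\le m_\F\le2$. Writing $A_\F=\bigcup_\T F_\T$, we require the following.

\begin{itemize}
\item[(F1)] For $Q\in\T$, the set $\gamma(F_\T\cap Q)$ is $(2\alpha_\F,B_\F,d)$-spread at scale $|Q|$.
\item[(F2)] If a dyadic interval $Q\subset I_\F$ contains a member of one of the trees, then
\[
|A_\F\cap Q|+\alpha_\F\,\big|\gamma(A_\F\cap Q)+B_\F(|Q|)\big|\lesssim m_\F|Q|.
\]
\item[(F3)] No point lies in more than $e^{CH}$ of the tops $I_\T$.
\end{itemize}

Thus $m_\F$ bounds the density of the forest in the intervals, and $\alpha_\F$ plays the role of its density within its own Bohr neighborhood.

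\begin{proposition}\label{dec}
Let $I_0$ be a dyadic interval and let $\mathcal D$ be the set of its dyadic subintervals of length at least some $\ell>0$. Let $F\subset I_0$, and let $B_0$ be a $3L^8$-refinement of the trivial datum. There is a finite family of $(\gamma,d)$-forests, made of intervals of $\mathcal D$ and with $I_\F\in\mathcal D$, such that:
\begin{itemize}
\item[(a)] each $B_\F$ is a $3Ld$-refinement of $B_0$;
\item[(b)] for each $Q\in\mathcal D$ the sets $F_\T\cap Q$, as $\T$ runs over the trees of all forests with $Q\in\T$, partition $F\cap Q$;
\item[(c)] $\sum_\F m_\F|I_\F|\lessapprox|F|+K^{-2}|I_0|$.
\end{itemize}
\end{proposition}

By (c), (F3) and the lower bound on $m_\F$, we also have
\begin{equation}\label{crude}
\sum_\F|I_\F|+\sum_\F\sum_{\T\in\F}|I_\T|\le e^{CH}|I_0| .
\end{equation}

\begin{proof}
We may assume $F\ne\emptyset$.

\emph{Step 1: removal of dense subsets.} We construct \emph{pieces} $(A,I,B,\alpha)$ with $A\subset I\in\mathcal D$. The first is $(F,I_0,B_0,K^{-2})$. Given a piece, we define sets $A_Q$ for the intervals $Q\subset I$ of $\mathcal D$, in decreasing order of length. Start with $A$ if $Q=I$, and with $A_{\widehat Q}\cap Q$ otherwise. As long as the current set has a nonempty subset $A'$ with
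\[
|\gamma A'|\ge2\alpha\,|\gamma A'+B'(|Q|)|
\]
for some $d$-refinement $B'$ of $B$, remove $A'$ and declare $(A',Q,B',2\alpha)$ a piece of the next generation. By \eqref{vol} we have $|A'|\ge e^{-2H}|Q|$, so the removal stops. The remaining set is $A_Q$. Then $\gamma A_Q$ is $(2\alpha,B,d)$-spread at scale $|Q|$.

Every piece has $\alpha\le1$, so there are at most $3L$ generations after the first. The sets $A$ of one generation are disjoint. For each $Q$, the sets $A_Q$ of the pieces with $I\supset Q$ partition $F\cap Q$.

Attach to each piece the function $v=\one_A+\alpha\one_{A+\gamma^{-1}B(|I|)}$. Every piece but the first has $\int v\le2|A|$. Therefore
\begin{equation}\label{sumv}
\sum_{\text{pieces}}\int v\lesssim L|F|+K^{-2}|I_0|.
\end{equation}

\emph{Step 2: stopping.} Fix a piece. Let $m(Q)$ be the least power of two that is at least $\inf_Q\M v$. By \eqref{vol}, $e^{-3H}\le m(Q)\le2$. Call $Q'$ an \emph{event} if a set was removed from this piece at $Q'$, and let $n(Q)$ be the number of events containing $Q$. The events have total length at most $e^{2H}|A|$. Both $m(Q)$ and $n(Q)$ are nondecreasing as $Q$ shrinks.

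Let $n_0$ be a power of two in $[e^{2H},2e^{2H})$. Split the intervals $Q\subset I$ of $\mathcal D$ into maximal trees $\mathcal R$ on which $m=m(Q)$ and $q=\lfloor n(Q)/n_0\rfloor$ are constant. Each top is a maximal interval with its value of $m$, or a maximal interval with its value of $q\ge1$. For fixed $m$, the tops of the first kind are disjoint subsets of $\{\M v>m/2\}$. The tops of the second kind have total length at most
\[
\sum_{q\ge1}\Big|\Big\{\sum_{Q'\text{ event}}\one_{Q'}\ge qn_0\Big\}\Big|\le\frac{e^{2H}|A|}{n_0}\le|A| .
\]
Hence $\sum_{\mathcal R}m|I_{\mathcal R}|\lesssim H\int v$. Integrating $v$ over a fixed dilate of $Q$ shows that, for $Q\in\mathcal R$,
\begin{equation}\label{locdens}
|A\cap Q|+\alpha|\gamma(A\cap Q)+B(|Q|)|\lesssim m|Q| .
\end{equation}

\emph{Step 3: binary expansion.} Fix $\mathcal R$, and put $n'(Q)=n(Q)-qn_0\in[0,n_0)$ for $Q\in\mathcal R$. If $y\in A$ is removed at $Q_y$, put $n'(y)=\min\{n(Q_y)-qn_0,n_0\}$. If $y$ is never removed, put $n'(y)=n_0$. For $Q\in\mathcal R$ and $y\in A\cap Q$, we have $y\in A_Q$ exactly when $n'(Q)<n'(y)$. This holds exactly when there is an $i\le\log_2n_0$ such that
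\[
\lfloor2^{-i}n'(Q)\rfloor\ \text{is even}\qquad\text{and}\qquad\lfloor2^{-i}n'(y)\rfloor=\lfloor2^{-i}n'(Q)\rfloor+1,
\]
and this $i\ge0$ is unique.

For each $i$ we form a forest with data $(I_{\mathcal R},B,\alpha,m)$. Its trees are the maximal trees $\T\subset\mathcal R$ on which $\lfloor2^{-i}n'(Q)\rfloor$ takes a constant even value $h$, and
\[
F_\T=\{y\in A\cap I_\T:\lfloor2^{-i}n'(y)\rfloor=h+1\}.
\]
Trees with the same $h$ have disjoint tops. So the sets $F_\T$ of one forest are disjoint, and (F3) holds. For $Q\in\mathcal R$, the sets $F_\T\cap Q$ with $\T\ni Q$, over all $i$, partition $A_Q$. This gives (F1) and (b). Property (F2) is \eqref{locdens}. There are $O(H)$ values of $i$, so (c) follows from \eqref{sumv} and Step 2.
\end{proof}

\section{The model sums for $\Lambda_{\vec\beta}$}\label{secmodel}

Let $\vec\gamma$ be a unit vector orthogonal to $\vec\beta$ and to $(1,1,1)$. Its entries are nonzero, and the ratios $\beta_j/\gamma_j$ are distinct. Fix a nonzero even function $\phi$ such that $\widehat\phi\ge0$ is supported in a small neighborhood of the origin, to be specified in Section \ref{secsize}, and
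\[
|\phi(x)|+|\phi'(x)|\lesssim e^{-\sqrt{|x|}}.
\]
One can take for $\widehat\phi$ a Gevrey bump. On $X=\R\times\R\times(0,\infty)$, with Lebesgue measure, define
\[
V_jf(x,\eta,s)=\int f(y)\,e\big(-(\gamma_j\eta+\beta_j/s)y\big)\,s^{-1}\phi\Big(\frac{y-x}{s}\Big)\,dy .
\]
Put $\Lambda_{x,s}(f_1,f_2,f_3)=\int\prod_jV_jf_j(x,\eta,s)\,d\eta$. For bounded $f_j$, Fourier inversion gives
\begin{equation}\label{kernel}
\Lambda_{x,s}(f_1,f_2,f_3)=\sqrt3\iint e(t/s)\prod_{j=1}^3f_j(y_j)\,s^{-1}\phi\Big(\frac{y_j-x}{s}\Big)\,du\,dt,
\end{equation}
where $y_j=u-\beta_jt$. Note that $\sum_j\gamma_jy_j=0$ in this integral. Integration in $x$ and $s$ produces a kernel in $t$ whose Fourier transform is a nonzero multiple of $\one_{(0,\infty)}$. Hence
\begin{equation}\label{repr}
\Lambda_{\vec\beta}(f_1,f_2,f_3)=c_1\iint\Lambda_{x,s}(f_1,f_2,f_3)\,dx\,ds+c_2\int f_1f_2f_3 .
\end{equation}
The integral converges absolutely, and the identity holds for $f_j\in L^3$; see \cite[Section 6]{DT}.

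Let $D$ be a power of two in $[H^4,2H^4)$. For a dyadic interval $Q$ put
\[
X_Q=\Big\{(x,s):x\in\tfrac12Q,\ \frac{|Q|}{2D}<s\le\frac{|Q|}{D}\Big\},\qquad\Lambda_Q=\iint_{X_Q}\Lambda_{x,s}\,dx\,ds,
\]
where $\frac12Q$ is the middle half of $Q$. The sets $X_Q$ are disjoint. If the grid is translated at random, each point $(x,s)$ in a given compact range of scales lies in some $X_Q$ with probability $1/2$. It therefore suffices to bound the \emph{model sums} $\sum_Q|\Lambda_Q|$ over finite collections of dyadic intervals. The absolute value stands outside the integral in $\eta$, which distinguishes these sums from the unbounded ones of \cite{Lac}.

Let $\eps=e^{-H^2/4}$ and $w_Q(y)=(1+\operatorname{dist}(y,Q)/|Q|)^{-10}$. The number $\eps$ is much smaller than every $e^{-CH}$. For $(x,s)\in X_Q$,
\begin{equation}\label{decay}
(|\phi|+|\phi'|)\Big(\frac{y-x}{s}\Big)\lesssim(\one_Q(y)+\eps)\,w_Q(y).
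\end{equation}
By \eqref{kernel}, if $f_j$ vanishes on $Q$ and the other two functions are bounded by $1$, then
\begin{equation}\label{tail}
|\Lambda_Q(f_1,f_2,f_3)|\lessapprox\eps\int|f_j|\,w_Q .
\end{equation}
We sum such errors with the following estimate, valid for any dyadic interval $J$:
\begin{equation}\label{boundary}
\sum_{Q\subset J}\int_{\R\setminus J}w_Q+\sum_{Q\cap J=\emptyset,\ |Q|\le|J|}\int_Jw_Q\lesssim|J| .
\end{equation}
It holds because the intervals of each length $\ell\le|J|$ contribute $O(\ell)$.

\begin{lemma}\label{insert}
In the setting of Proposition \ref{dec}, let $|f|\le1$ vanish on $I_0\setminus F$, and put $f^Q=\sum_{\T\ni Q}f\one_{F_\T}$. For any functions $g_Q,h_Q$ bounded by $1$,
\[
\sum_{Q\in\mathcal D}|\Lambda_Q(f-f^Q,g_Q,h_Q)|\le e^{CH}\eps|I_0| .
\]
The same holds with the first two arguments exchanged.
\end{lemma}

\begin{proof}
By property (b), $f-f^Q$ vanishes on $Q$, so \eqref{tail} applies. The points outside $I_0$ are handled by \eqref{boundary} with $J=I_0$. For $y\in I_0$, let $Q'\ni y$ be dyadic with $|Q'|=|Q|$. Then $f(y)=f^{Q'}(y)$, so $|f-f^Q|(y)$ is at most the number of trees containing exactly one of $Q,Q'$. For each such tree, the top or one of the leaves contains exactly one of $Q,Q'$. Apply \eqref{boundary} to all tops and leaves, and use \eqref{crude}.
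\end{proof}

\section{Tents, size, and a fourth power estimate}\label{secsize}

\subsection{Size and energy}
Fix a large constant $R$. For an interval $I$ and $\xi\in\R$, define the \emph{tent} $T=T(I,\xi)$ and its lacunary parts by
\begin{align*}
T&=\{(x,\eta,s):x\in I,\ s\le|I|,\ |\eta-\xi|\le R/s\},\\
T_j&=\{(x,\eta,s)\in T:|\gamma_js(\eta-\xi)+\beta_j|\ge\kappa\}.
\end{align*}
Here $\kappa>0$ is so small that every point of $T$ lies in at least two of the $T_j$. We take the support of $\widehat\phi$ much smaller than $\kappa$. All these choices depend only on $\vec\beta$. Put
\[
\size_j(G)=\sup|G|+\sup_T\Big(\frac1{|I|}\int_{T_j}|G|^2\Big)^{1/2}.
\]
By Cauchy-Schwarz,
\begin{equation}\label{single}
\int_T|G_1G_2G_3|\lesssim|I|\prod_j\size_j(G_j).
\end{equation}

We use the standard size lemma in the following continuous form. It is the case $p=2$ of \cite[Theorem 5.1]{DT}, after the change of variable $\eta\mapsto\gamma_j\eta+\beta_j/s$.

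\begin{lemma}\label{DTlemma}
For $f\in L^2(\R)$ and $\lambda>0$ there is a union $U$ of tents $T(I,\xi)$ with $\sum|I|\lesssim\lambda^{-2}\|f\|_2^2$ and $\size_j(\one_{X\setminus U}V_jf)\le\lambda$.
\end{lemma}

\begin{lemma}\label{energy}
Let $0\le G_j\le|V_j\ff_j|$, where $\ff_j$ is Hilbert space valued and $\|\ff_j\|_2\le E_j$ for $j=1,2,3$. Suppose that $\size_j(G_j)\le S_j$ for $j=1,2$. Then
\[
\int_XG_1G_2G_3\lesssim S_1E_2E_3\log\Big(2+\frac{E_1S_2}{S_1E_2}\Big).
\]
The same holds after any permutation of the indices.
\end{lemma}

\begin{proof}
Put $S_3=\infty$. We claim that
\begin{equation}\label{levels}
\int_XG_1G_2G_3\lesssim\sum_{n\in\mathbb Z}4^n\prod_{j=1}^3\min\{S_j,2^{-n}E_j\}.
\end{equation}
For scalar functions, let $U_n$ be the union of the three sets given by Lemma \ref{DTlemma} with $\lambda=2^{-n}E_j$. The $G_j$ vanish outside $\bigcup_nU_n$, and every other point lies in a first $U_n$. Apply \eqref{single} on $U_n\setminus U_{n-1}$.

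In general, let $f_j^\omega$ be the sum of the coordinates of $\ff_j$ multiplied by independent standard complex Gaussians, independently for $j=1,2,3$. At each point, $V_jf_j^\omega$ is Gaussian with variance $|V_j\ff_j|^2$. Hence $G_j\lesssim\mathbb E\min\{G_j,|V_jf_j^\omega|\}$. Apply the scalar case to these minima and take expectations. The right side of \eqref{levels} is concave in each $E_j$, so the claim follows.

In \eqref{levels}, the terms with $2^n\ge E_1/S_1$ and those with $2^n\le E_2/S_2$ are dominated by geometric series with sum $O(S_1E_2E_3)$. Each remaining term is at most $S_1E_2E_3$.
\end{proof}

\subsection{A size estimate from the leaves}
Suppose we are given pairwise disjoint trees $\T$ and Hilbert space valued functions $\ff_\T$. We write $V_j[\ff_\T]$ for the function on $X$ that equals $|V_j\ff_\T|$ when $(x,s)\in X_Q$ with $Q\in\T$, and vanishes at the other points.

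\begin{lemma}\label{leafsize}
Assume that $|\ff_\T|\le e^{CH}$. For each leaf $J$ of each tree $\T$, let $\sigma_{\T,J}\ge e^{-CH}$ be such that
\[
\Big|\int_{J'}\ff_\T(y)e(-\xi y)\,dy\Big|\le\sigma_{\T,J}|J|
\]
for all intervals $J'\subset J$ and all $\xi\in\R$. Assume also that
\[
\sum_\T\sum_{J\subset Q}\sigma_{\T,J}^2|J|\le\sigma^2|Q|
\]
for every dyadic $Q$. Then $\size_j(V_j[\ff_\T])\lessapprox\sigma$.
\end{lemma}

\begin{proof}
Consider a tent $T(I,\xi)$. The hypotheses are invariant under modulation, so let $\xi=0$. At a point of the tent with $(x,s)\in X_Q$ we have $V_j\ff=\int\ff\psi$, where by \eqref{decay}
\[
|\psi|+|Q||\psi'|\lessapprox|Q|^{-1}(\one_Q+\eps)\,w_Q .
\]
The intervals $Q$ that occur lie in at most two dyadic intervals of length at most $4D|I|$. Fix one of them, $Q^*$, and a tree $\T$ with a member in $Q^*$. Then $I'=Q^*\cap I_\T$ belongs to $\T$ and is partitioned by leaves. We drop $\T$ from the notation, and write $\sigma_0=e^{-CH}$ for the lower bound on the $\sigma_J$.

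Let $\mathbf a$ equal the mean of $\ff$ on each leaf $J\subset I'$, and vanish outside $I'$. Then $|\mathbf a|\le\sigma_J$ on $J$. On $T_j$, the function $\psi$ has frequencies of modulus comparable to $1/s$. By Plancherel's theorem,
\[
\int_{T_j}|V_j\mathbf a|^2\lesssim\|\mathbf a\|_2^2\le\sum_{J\subset I'}\sigma_J^2|J| .
\]

Now let $Q\in\T$ with $Q\subset I'$. On a leaf with $|J|<|Q|$ we integrate by parts, using a primitive of $\ff-\mathbf a$ that vanishes at the endpoints of $J$ and is bounded by $2\sigma_J|J|$. The other leaves, and the complement of $I'$, are disjoint from $Q$. There we use $\eps|\ff-\mathbf a|\le\sigma_0$. After Cauchy-Schwarz, this gives
\begin{equation}\label{osc}
|Q|\Big|\int(\ff-\mathbf a)\psi\Big|^2\lessapprox\sum_{J\subset I'}\sigma_J^2\min\Big\{1,\frac{|J|}{|Q|}\Big\}\int_Jw_Q+\sigma_0^2\int_{\R\setminus I'}w_Q .
\end{equation}
The part of the tent over $X_Q$ has measure $O(|Q|)$. No $Q\in\T$ is contained in a leaf. So by \eqref{boundary} and a geometric series, the sum of \eqref{osc} over $Q$ is $\lessapprox\sum_{J\subset I'}\sigma_J^2|J|$. Summing over the trees gives $\lessapprox\sigma^2|Q^*|\lessapprox\sigma^2|I|$.

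For the supremum at a point $(x,\eta,s)$ with $(x,s)\in X_Q$, take $\xi=\eta$ and $I'=Q$. Then \eqref{osc} and the bound on $\mathbf a$ give $|V_j\ff|^2\lessapprox|Q|^{-1}\sum_{J\subset Q}\sigma_J^2|J|\le\sigma^2$.
\end{proof}

\subsection{The fourth power estimate}
Consider pairwise disjoint trees of subintervals of $[0,1)$, with tops overlapping at most $e^{CH}$ times. Let $\ff_\T$ be Hilbert space valued, supported on $I_\T$, and bounded by $e^{CH}$. For a leaf $J$ of $\T$ put
\[
c_{\T,J}(n)=\frac1{|J|}\int_J\ff_\T(y)\,e(-ny/|J|)\,dy,\qquad n\in\mathbb Z .
\]
We call the family $(\ff_\T)$ \emph{normalized} if there are numbers $m_{\T,J}\ge0$ such that
\begin{equation}\label{normalized}
\sum_n|c_{\T,J}(n)|^4\le m_{\T,J}^2,\qquad\sum_\T\sum_{J\subset Q}m_{\T,J}|J|\le|Q|
\end{equation}
for every dyadic $Q\subset[0,1)$.

\begin{proposition}\label{fourth}
For two normalized families $(\ff_{\T_1})$, $(\ff_{\T_2})$ and any Hilbert space valued function $\ff_3$,
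\[
\int_XV_1[\ff_{\T_1}]\,V_2[\ff_{\T_2}]\,|V_3\ff_3|\lessapprox\|\ff_3\|_2 .
\]
\end{proposition}

\begin{proof}
Consider either family. Adding a sufficiently small $e^{-CH}$ to each $m=m_{\T,J}$ costs a factor of two in \eqref{normalized}, so assume $m\ge e^{-CH}$. Choose an integer $k_0\le CH$ with $\sum_\T\|\ff_\T\|_2^2\le4^{k_0}$.

On each leaf we split the Fourier series of $\ff_\T$ into layers $\ff_\T^k$, $0\le k\le k_0$. For $k<k_0$, the layer $k$ keeps the coefficients with
\[
2^{-k-1}\sqrt m<|c(n)|\le2^{-k}\sqrt m .
\]
The last layer keeps the rest. Write $c^k$ for the coefficients of layer $k$. For $k<k_0$, \eqref{normalized} gives
\[
\sum_n|c^k(n)|^2\le4^{k+1}m,\qquad\sum_n|c^k(n)|\le8^{k+1}\sqrt m .
\]
Consequently all layers, including the last, are bounded by $e^{CH}$ and satisfy
\begin{equation}\label{layerE}
\sum_\T\|\ff_\T^k\|_2^2\lesssim4^k .
\end{equation}

For an interval $J'\subset J$ and $\xi\in\R$,
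\[
\Big|\int_{J'}\ff_\T^k(y)e(-\xi y)\,dy\Big|\lesssim|J|\sum_n\frac{|c^k(n)|}{1+\big|n-\xi|J|\big|}\lessapprox2^{-k}\sqrt m\,|J| .
\]
In the last step we use the bound on each coefficient for the $e^{CH}$ terms nearest to $\xi|J|$, and Cauchy-Schwarz for the others. Lemma \ref{leafsize} and \eqref{normalized} now give
\begin{equation}\label{layerS}
\size_j(V_j[\ff^k_\T])\lessapprox2^{-k}.
\end{equation}

The function $V_j[\ff_\T^k]$ is dominated by $|V_j\ff|$, where $\ff=(\ff_\T^k)_\T$ takes values in an $\ell^2$ sum of Hilbert spaces. So Lemma \ref{energy} applies to any pair of layers $k_1,k_2$. If $k_1\ge k_2$, then \eqref{layerE} and \eqref{layerS} give the bound $\lessapprox2^{-k_1}2^{k_2}\|\ff_3\|_2\le\|\ff_3\|_2$. The other case is symmetric. There are $O(H^2)$ pairs of layers.
\end{proof}

\section{Forest estimates}\label{secforest}

\begin{proposition}\label{forest}
Let $\F_1$ be a $(\gamma_1,L^7)$-forest and $\F_2$ a $(\gamma_2,L^5)$-forest, with data $(I_j,B_j,\alpha_j,m_j)$. Suppose that $I_2\subset I_1$ and that $B_2$ is a $3L^6$-refinement of $B_1$. Then, for $|f_1|,|f_2|,|f_3|\le1$,
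\[
\sum_{\T_1\in\F_1}\sum_{\T_2\in\F_2}\sum_{Q\in\T_1\cap\T_2}\big|\Lambda_Q(f_1\one_{F_{\T_1}},f_2\one_{F_{\T_2}},f_3)\big|\lessapprox m_1m_2|I_2| .
\]
\end{proposition}

\begin{proof}
\emph{Localization.} Split the relevant dyadic lengths up to $|I_2|$ by Lemma \ref{ranges}, applied to $B_2$. It suffices to fix a range $[s_-,s_+]$ and a dyadic $Q_0\subset I_2$ of length $s_+$, and to bound the terms with $Q\subset Q_0$, $|Q|\ge s_-$ by $\lessapprox m_1m_2|Q_0|$. By scaling and translation, let $Q_0=[0,1)$.

Cut all trees down to these intervals, and replace each $F_\T$ by $F_\T\cap Q_0$. By \eqref{tail} and \eqref{boundary} the error is $\lessapprox\eps$, which is acceptable. Put $A_j=A_{\F_j}\cap Q_0$. We may assume that both sets are nonempty and that some term is left, so that (F2) applies to $Q_0$ for both forests. Every $L^5$-refinement of $B_2$ is an $L^7$-refinement of $B_1$. Hence, by (F1), for $j=1,2$ and each leaf $J$ of a tree $\T\in\F_j$,
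\begin{equation}\label{leafspread}
\gamma_j(F_\T\cap J)\text{ is }(2\alpha_j,B_2,L^5)\text{-spread at scale }|\widehat J|\in[s_-,1].
\end{equation}

\emph{The window.} Let $N=N_{B_2,1}$ and put
\[
\chi=e^{-H^4N},\qquad\Gamma=\chi*\chi,\qquad Z=\int\Gamma^2 .
\]
We also need the slightly wider functions $\tilde\chi=e^{-(H^4-H^2)N}$ and $W=(\tilde\chi*\tilde\chi)^2$.

The quantity $Z(\lambda)=\|e^{-\lambda N}*e^{-\lambda N}\|_2^2$ is log-convex in $\lambda$. By \eqref{vol}, it lies in $[e^{-CH},1]$ for $H^4/2\le\lambda\le H^4$. Therefore
\[
\int W=Z(H^4-H^2)\le Z^{1-2H^{-2}}\lesssim Z .
\]
Subadditivity of $N$ gives $W(t+v)\le e^{2H^4N(v)}W(t)$. We claim that
\begin{equation}\label{equi}
\int_{|t|\le2s}W\lessapprox sZ,\qquad s_-\le s\le1 .
\end{equation}
This is clear if $s\ge H^{-4}$. Otherwise, for each $|u|\le H^{-4}$, Lemma \ref{ranges} gives $v$ with $|v-u|\le s_-$ and $N(v)\le2H^{-4}$. Then
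\[
\int_{|t|\le2s}W\lesssim\int_{|t-u|\le3s}W,
\]
and averaging over $u$ proves \eqref{equi}.

\emph{Lifting.} Define the weights
\[
p_j(a)=\exp\Big(-H^2\inf_{y\in A_j}N(a-\gamma_jy)\Big),\qquad j=1,2 .
\]
The infimum is less than $1$ on the set $\gamma_jA_j+B_2(1)$, which is contained in $\gamma_jA_j+B_j(1)$. The rest of the line contributes $O(e^{-H^2})$ to $\int p_j$. By (F2),
\begin{equation}\label{pmass}
\int p_j\lesssim m_j/\alpha_j .
\end{equation}

For $\T\in\F_j$, $j=1,2$, define a function with values in $L^2(da_j)$ by
\[
\ff_\T(y)(a_j)=f_j(y)\one_{F_\T}(y)\,\chi(\gamma_jy-a_j)\,p_j(a_j)^{-1/2}.
\]
Define a function with values in $L^2(da_1da_2)$ by
\[
\ff_3(y)(a_1,a_2)=f_3(y)\,\Gamma(\gamma_3y+a_1+a_2)\,p_1(a_1)^{1/2}p_2(a_2)^{1/2}.
\]
Whenever $\sum_j\gamma_jy_j=0$, we have
\[
\iint\chi(\gamma_1y_1-a_1)\chi(\gamma_2y_2-a_2)\Gamma(\gamma_3y_3+a_1+a_2)\,da_1da_2=Z .
\]
Insert this identity in \eqref{kernel}. For fixed $a_1,a_2$, return to the definition of $\Lambda_{x,s}$, and then apply Cauchy-Schwarz in $a_1,a_2$. We obtain
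\begin{equation}\label{lift}
\big|\Lambda_{x,s}(f_1\one_{F_{\T_1}},f_2\one_{F_{\T_2}},f_3)\big|\le\frac1Z\int|V_1\ff_{\T_1}|\,|V_2\ff_{\T_2}|\,|V_3\ff_3|\,d\eta .
\end{equation}
By \eqref{pmass},
\begin{equation}\label{third}
\|\ff_3\|_2^2\lesssim Z\,\frac{m_1m_2}{\alpha_1\alpha_2}.
\end{equation}

\emph{Fourth powers.} Let $J$ be a leaf of $\T\in\F_j$, and put $F'=F_\T\cap J$. For $y\in A_j$ we have $\chi(\gamma_jy-a)p_j(a)^{-1/2}\le\tilde\chi(\gamma_jy-a)$. So $|\ff_\T|\lesssim1$, and the autocorrelation
\[
\mathsf A(t)=\int\big\langle(\ff_\T\one_J)(y+t),(\ff_\T\one_J)(y)\big\rangle\,dy
\]
satisfies $|\mathsf A(t)|^2\le|F'\cap(F'+t)|^2\,W(\gamma_jt)$. It is supported in $|t|\le|J|$, and
\[
|c_{\T,J}(n)|^2=|J|^{-2}\int\mathsf A(t)e(-nt/|J|)\,dt .
\]
We apply Parseval's identity, then Proposition \ref{inverse} to the set $\gamma_jF'$ using \eqref{leafspread}, and then \eqref{equi}. This gives
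\[
\sum_n|c_{\T,J}(n)|^4\le\frac2{|J|^3}\int|\mathsf A|^2\lesssim\frac{\alpha_j^2|F'|^2}{|J|^3}\int_{|t|\le2|\widehat J|}W\lessapprox\alpha_j^2Z\Big(\frac{|F'|}{|J|}\Big)^2 .
\]

If a dyadic $Q\subset Q_0$ contains a leaf, then $Q$ or its parent contains a member of a tree and lies in $Q_0$. The sets $F_\T$ are disjoint, so (F2) gives
\[
\sum_{\T\in\F_j}\sum_{J\subset Q}|F_\T\cap J|\le|A_j\cap Q|\lesssim m_j|Q| .
\]
Take $m_{\T,J}$ to be a small constant multiple of $|F_\T\cap J|/(m_j|J|)$. We see that $(\ff_\T)_{\T\in\F_j}$ becomes normalized after division by $(\alpha_jm_j)^{1/2}Z^{1/4}$ and a factor $\lessapprox1$.

By \eqref{lift}, \eqref{third} and Proposition \ref{fourth}, the sum to be estimated is
\[
\lessapprox\frac1Z\cdot(\alpha_1m_1)^{1/2}Z^{1/4}\cdot(\alpha_2m_2)^{1/2}Z^{1/4}\cdot\Big(Z\frac{m_1m_2}{\alpha_1\alpha_2}\Big)^{1/2}=m_1m_2 .\qedhere
\]
\end{proof}

\section{Proofs of the main results}\label{secproof}

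\subsection{Proof of Theorem \ref{main}}
By symmetry in the first two indices and by scaling, assume that
\[
|F_1|\le|F_2|,\qquad\max\{|F_2|,|F_3|\}=1 .
\]
Let $K$ be the larger of $1/\min_j|F_j|$ and the large constant fixed at the outset. Put
\[
E=\{\M\one_{F_2}>4|F_2|\},\qquad F_3'=F_3\setminus E .
\]
Then $|E|\le1/2$, and $E$ is empty if $|F_2|\ge1/4$. So $F_3'$ is major.

The last term of \eqref{repr} vanishes if $|F_2|<1/4$. Otherwise it is $\lesssim|F_1|\le4|F_1||F_2|$. It remains to prove that
\begin{equation}\label{goal}
\sum_Q|\Lambda_Q(f_1,f_2,f_3)|\lessapprox|F_1||F_2|
\end{equation}
for any finite collection of dyadic intervals. Note that $|F_1||F_2|\ge K^{-2}$. We split the intervals into three groups.

\emph{Intervals contained in $E$.} Apply \eqref{tail} to $f_3$, and \eqref{boundary} to the maximal dyadic subintervals of $E$. The contribution is $\lessapprox\eps$.

\emph{Intervals not contained in $\Omega=\{\M\one_{F_3}>1/K\}$.} Together with their ancestors up to a fixed large length, these form trees with disjoint tops. The set $F_3$ has density at most $2/K$ in each leaf. On these trees, Lemma \ref{leafsize} shows that $V_3f_3$ has size $\lessapprox1/K$ and $V_1f_1$ has size $\lessapprox1$. By Lemma \ref{energy}, the contribution is
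\[
\lessapprox K^{-1}(|F_1||F_2|)^{1/2}\le|F_1||F_2| .
\]

\emph{The remaining intervals.} These lie in the maximal dyadic subintervals $I_0$ of $\Omega$, and $\sum|I_0|\le2K$. Fix $I_0$, and let $\ell$ be the smallest length in our collection.

Apply Proposition \ref{dec} to $F_1\cap I_0$, with $\gamma=\gamma_1$, $d=L^7$ and the trivial datum. By Lemma \ref{insert}, we may replace $f_1$ in $\Lambda_Q$ by $\sum_{\T_1\ni Q}f_1\one_{F_{\T_1}}$. Forests $\F_1$ with $I_{\F_1}\subset E$ contain none of the remaining intervals, and we discard them. The others satisfy $|F_2\cap I_{\F_1}|\le4|F_2||I_{\F_1}|$.

For each such $\F_1$, apply Proposition \ref{dec} to $F_2\cap I_{\F_1}$ in $I_{\F_1}$, with $\gamma=\gamma_2$, $d=L^5$ and $B_0=B_{\F_1}$. Use Lemma \ref{insert} again, now on $f_2$. By \eqref{crude}, all the errors add up to at most $e^{CH}\eps|I_0|$.

Each resulting pair $\F_1,\F_2$ satisfies the hypotheses of Proposition \ref{forest}. Using property (c) twice, we bound the main terms by a factor $\lessapprox1$ times
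\begin{align*}
\sum_{\F_1}m_{\F_1}\sum_{\F_2}m_{\F_2}|I_{\F_2}|
&\lessapprox\sum_{\F_1}m_{\F_1}\big(|F_2\cap I_{\F_1}|+K^{-2}|I_{\F_1}|\big)\\
&\lesssim|F_2|\sum_{\F_1}m_{\F_1}|I_{\F_1}|\\
&\lessapprox|F_2|\big(|F_1\cap I_0|+K^{-2}|I_0|\big).
\end{align*}
The sum over $I_0$ is at most $|F_2|(|F_1|+2/K)\le3|F_1||F_2|$. This proves \eqref{goal} and the theorem.\qed

\subsection{Proof of Corollary \ref{level}}
Assume $|F_1|\le|F_2|$, and let $t$ be the measure of the level set. By \eqref{LT} with exponents $(2,2)$ and $(2,\infty)$,
\[
\lambda t\lesssim(|F_1||F_2|)^{1/2},\qquad\lambda^2t\lesssim|F_1| .
\]
If $t\le|F_1|$, the first bound gives $\lambda t^2\lesssim|F_1||F_2|$. Otherwise, apply Theorem \ref{main} with the level set as $F_3$. With $\mu=\max\{t,|F_2|\}$, we get
\[
\lambda t^2\lesssim|F_1||F_2|\,\frac t\mu\log^M\Big(\frac{e\mu}{t}\cdot\frac t{|F_1|}\Big)\lesssim|F_1||F_2|\log^M(e+1/\lambda),
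\]
where the last step uses the second bound.\qed

\section{Interior estimates and Orlicz bounds for $\BHT$}\label{seccor}

The first consequence of Theorem \ref{main} concerns the blow-up of \eqref{LT} at the corner.

\begin{corollary}\label{blowup}
Let $1<p_1,p_2\le3/2$ and $1/p=1/p_1+1/p_2$. Then
\[
\|\BHT(f_1,f_2)\|_p\lesssim\max\{p_1',p_2'\}^{2M+4}\,\|f_1\|_{p_1}\|f_2\|_{p_2}.
\]
\end{corollary}

Interpolation with the theorem of Lacey and Thiele recovers \eqref{LT} for all $p>1/2$ and all non-degenerate slopes. The second consequence is a strong type bound at $p=1/2$ itself.

\begin{corollary}\label{orlicz}
For $f_1,f_2$ supported in $[-1,1]$,
\[
\|\BHT(f_1,f_2)\|_{L^{1/2}(\R)}\lesssim\|f_1\|_{L\log^{M+4}L}\,\|f_2\|_{L\log^{M+4}L}.
\]
\end{corollary}

Here some power of the logarithm is needed. Take $f_1=n\one_{[0,1/n]}$ and $f_2(y)=|y|^{-1}\one_{\{1/n\le|y|\le1\}}$. Then $|\BHT(f_1,f_2)(x)|\sim x^{-2}$ for $1/n\ll|x|\ll1$, so the left side is at least of order $\log^2n$. The product of the $L\log^AL$ norms is of order $\log^{2A+1}n$. Hence the estimate fails for every exponent $A<1/2$.

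\section{Proofs of the corollaries of Section \ref{seccor}}\label{seccorpf}

Let $g=\BHT(f_1,f_2)$ with $|f_j|\le\one_{F_j}$. Let $a\le b$ be the two numbers $|F_1|,|F_2|$, and let $g^\star$ be the decreasing rearrangement of $g$. We use \eqref{LT} for $t\le a$, and Theorem \ref{main} with $|F_3|=t$ for $t\ge a$. This gives
\begin{equation}\label{rearr}
g^\star(t)\lesssim
\begin{cases}
(a/t)^{1/2},&t\le a,\\
a\,t^{-1}\log^M(eb/a),&a\le t\le b,\\
ab\,t^{-2}\log^M(et/a),&t\ge b.
\end{cases}
\end{equation}
By density, it suffices to prove both corollaries for simple functions.

\subsection{Proof of Corollary \ref{blowup}}
Let $\delta=1/\max\{p_1',p_2'\}$. Then $2p-1\ge\delta$ and $p\le3/4$. Integrating \eqref{rearr}, we get
\[
\|g\|_p\lesssim\delta^{-M-2}\,ab^{1/p-1}\log^M(eb/a)\lesssim\delta^{-2M-2}\,|F_1|^{1/p_1}|F_2|^{1/p_2}(a/b)^{\delta/2}.
\]
Now write general functions as $f_j=\sum_{k\in\mathbb Z}f_{j,k}$, where $|f_{j,k}|\le f_j^\star(2^k)\one_{F_{j,k}}$ and $|F_{j,k}|=2^k$. The numbers $c_{j,k}=2^{k/p_j}f_j^\star(2^k)$ have $\ell^{p_j}$ norm $\lesssim\|f_j\|_{p_j}$. Since $\|\cdot\|_p^p$ is subadditive,
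\[
\|\BHT(f_1,f_2)\|_p^p\lesssim\delta^{-(2M+2)p}\sum_{k,l}(c_{1,k}c_{2,l})^p\,2^{-p\delta|k-l|/2}.
\]
By H\"older's inequality for each fixed $k-l$, the sum is $\lesssim\delta^{-1}\|f_1\|_{p_1}^p\|f_2\|_{p_2}^p$. As $1/p\le2$, the corollary follows.\qed

\subsection{Proof of Corollary \ref{orlicz}}
If $F_1,F_2\subset[-2,2]$, then $g$ is supported in an interval of length $\lesssim1$. Integrating \eqref{rearr}, we get
\[
\|g\|_{1/2}\lesssim|F_1||F_2|\log^{M+2}(e+1/a).
\]
Let $f_1,f_2$ have Orlicz norm one. Split $f_j$ according to the sets $\{|f_j|\le1\}$, for $k=0$, and $\{2^{k-1}<|f_j|\le2^k\}$, for $k\ge1$. Enlarge the $k$-th set inside $[-2,2]$ to a set $F_{j,k}$ by adding measure $4^{-k}$. Then $\sum_k2^k|F_{j,k}|(1+k)^{M+4}\lesssim1$. By subadditivity and Cauchy-Schwarz,
\[
\|\BHT(f_1,f_2)\|_{1/2}^{1/2}\lesssim\prod_{j=1}^2\sum_{k\ge0}\big(2^k|F_{j,k}|(1+k)^{M+2}\big)^{1/2}\lesssim1 .
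\]
This proves the corollary.\qed

\end{document}
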